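\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Fp{\mathbb{F}_p}
\newcommand\cO{\mathcal{O}}
\newcommand\fa{\mathfrak{a}}
\newcommand\m{\mathfrak{m}}
\newcommand\ten{\otimes}
\newcommand\Spec{\mathrm{Spec}\,}
\newcommand\GL{\mathrm{GL}}
\newcommand\Mat{\mathrm{Mat}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Nm{\mathrm{Nm}}

\begin{document}
\title{Lagrange's Theorem for Group Schemes via Flat Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

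A finite group of order $N$ satisfies the identity $g^N=1$. Grothendieck asked whether a finite flat group scheme is likewise killed by its order (\cite{SGA} Exp.~VIII, 7.3.1). The answer is yes over a field, and hence over any reduced ring. Deligne proved that it is also yes over every ring, provided that the group is commutative (\cite{TO}). What is left is a problem in deformation theory, since it concerns non-commutative groups over Artinian rings.

Positive results on this problem have restricted either the depth of the deformation or the group being deformed. In \cite{Sch}, Schoof treats local rings of residue characteristic $p$ whose maximal ideal satisfies $\m^p=p\m=0$. In \cite{Tor}, Torti allows any Artinian base, but takes the special fibre from an explicit list. For the simplest bases, the rings $k[t]/t^m$ of characteristic $p$, these results cover all groups only when $m\le p$. Some restriction is needed: a group scheme of order $4$ which is not killed by $4$ was announced in 2026, over a ring in which $2$ is nilpotent but non-zero (\cite{Mat}; I quote this from memory, and make no use of it). That example says nothing about rings of characteristic $p$.

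In this paper, I answer Grothendieck's question over $k[t]/t^m$, for every $m$ and every group, in all characteristics $p\ge 7$. In fact the result applies to any ring of the form
$$
R=P/\fa,\qquad \fa \text{ an integrally closed ideal of a ring } P.
$$
This class contains the reduced rings, all quotients of Dedekind domains and of valuation rings, and the rings $k[x_1,\ldots,x_r]/(x_1,\ldots,x_r)^m$. Let $G$ be a finite flat group scheme of order $N$ over such a ring. I prove that:
\begin{enumerate}
\item if $R$ has characteristic $p\ge 7$, then $G$ is killed by $N$ (Theorem \ref{main});
\item if $R$ has characteristic $5$, $3$ or $2$, then $G$ is killed by $5N$, $3N$ or $4N$ respectively (Theorem \ref{main});
\item with no condition on the characteristic, the abstract group $G(R)$ is killed by $N$ (Theorem \ref{points}).
\end{enumerate}
Thus, for $p\ge7$, Lagrange's theorem survives deformation to any order over a smooth base. Over an arbitrary $\Fp$-algebra, it holds up to integral closure (Corollary \ref{closure}). I do not settle the question for arbitrary $\Fp$-algebras, and I do not know whether the extra factors for $p\le 5$ are needed.

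The third statement is proved first, by adapting Deligne's norm argument. It does not imply the others, because the coordinate ring of $G$ is usually not of the form allowed for $R$. To get beyond it, I make use of subgroup schemes which are not flat. Over $k[t]/t^m$, such a subgroup can be cut into \emph{layers}, each of which is a flat subgroup over a smaller truncation. Applying the third statement to the layers of centralisers, of the centre and of the Frobenius kernel leads to an alternative for connected $G$. Either $g^N-1$ vanishes so deeply at a finite set of test points that it must vanish identically, or $G$ is commutative modulo a large power of $t$. In the second case we have
$$
\text{nearly commutative}\ \Longrightarrow\ \text{nilpotent of class}<p\ \Longrightarrow\ \text{killed by }N,
$$
where the last step combines the theorems of Lazard and Deligne.

\tableofcontents

\section{Pre-requisites}

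Here we fix notation and state the known results on which the proofs rely. Rings are commutative, apart from rings of matrices.

\subsection{Finite Flat Group Schemes}

By a finite flat group scheme of order $N$ over $R$ we mean a group scheme $G=\Spec A$ with $A$ locally free of rank $N$ over $R$. Write $I\subset A$ for the augmentation ideal, and $\omega=I/I^2$.

\begin{definition}
$G$ is killed by $n$ if $g^n=1$ for all $R$-algebras $T$ and all $g\in G(T)$.
\end{definition}

It is enough to check this for the universal point $\mathrm{id}\in G(A)$, and it may be checked after any injective change of base ring. If $R$ is local, then $A$ is free, and the regular representation is a closed immersion $\rho:G\to\GL_N$. We write
$$
F\in \GL_N(A)
$$
for the image of the universal point. The entries of $F-1$ lie in $I$, and $G$ is killed by $n$ if and only if $F^n=1$.

\begin{theorem}\label{basics}
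Let $G$ be a finite flat group scheme over an Artinian local ring $R$.
\begin{enumerate}
\item The order of a finite flat closed subgroup $H$ divides that of $G$. If $H$ is normal, then it is the kernel of a homomorphism to a finite flat group scheme $G/H$ of order $|G|/|H|$.
\item The identity component $G^0$ is a finite flat normal subgroup, and $G/G^0$ is \'etale.
\item $\Omega_{A/R}\cong A\ten_R\omega$.
\item If $R$ is a perfect field $k$ of characteristic $p$, and $G$ is connected, then
$$
A\cong k[x_1,\ldots,x_d]/(x_1^{p^{e_1}},\ldots,x_d^{p^{e_d}}),\qquad e_i\ge1.
$$
In particular, $|G|$ is a power of $p$, and $|G|\ge p^{d}$, where $d=\dim\omega$.
\end{enumerate}
\begin{proof}
\cite{Tat} \S\S2--3, and \cite{Wat} \S14.4.
\end{proof}
\end{theorem}

\begin{theorem}[Deligne]\label{deligne}
A commutative finite flat group scheme is killed by its order.
\begin{proof}
\cite{TO} \S1.
\end{proof}
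\end{theorem}

\subsection{The Lazard Correspondence}

\begin{theorem}[Lazard]\label{lazard}
Given a prime $p$ and $e\ge1$, there is a group word $w(x,y)$ with the following property. If $\Gamma$ is any group of exponent dividing $p^e$ which is nilpotent of class at most $p-1$, then $x+y:=w(x,y)$ is a commutative group law on the set $\Gamma$, and $nx=x^n$ for all $n\in\Z$.
\begin{proof}
\cite{Laz}, or \cite{Khu} Ch.~10. The inverse Baker--Campbell--Hausdorff formula for $x+y$ has exponents in $\Z[1/(p-1)!]$, which we replace by integers congruent to them modulo $p^e$.
\end{proof}
\end{theorem}

\subsection{Integrally Closed Ideals}

The integral closure $\bar{\fa}$ of an ideal $\fa\subset P$ consists of those $r\in P$ which satisfy an equation $r^n+a_1r^{n-1}+\cdots+a_n=0$ with $a_i\in\fa^i$. The ideal is integrally closed if $\bar{\fa}=\fa$.

\begin{definition}
Call a ring \emph{valuative} if it is isomorphic to $P/\fa$ for some ring $P$ and some integrally closed ideal $\fa$.
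\end{definition}

\begin{examples}
Radical ideals, ideals of valuation rings and of Dedekind domains, and powers of the maximal ideal of a regular local ring are all integrally closed. Hence reduced rings are valuative, as are $\Z/m$ and $k[[x_1,\ldots,x_r]]/\m^m$.
\end{examples}

\begin{lemma}\label{arcs}
Every finitely generated subring of a valuative ring embeds in a product of rings $\cO/t^m$, where $\cO$ is a discrete valuation ring with uniformiser $t$.
\begin{proof}
Such a subring of $P/\fa$ has the form $P_0/\fa_0$, for $P_0\subset P$ finitely generated and $\fa_0=\fa\cap P_0$. The ring $P_0$ is Noetherian, and $\fa_0$ is integrally closed. Take $r\in P_0\setminus\fa_0$. By the valuative criterion (\cite{HS} Theorem 6.8.3), there is a map from $P_0$ to a discrete valuation ring $\cO$ with $r\notin\fa_0\cO$. (If the criterion supplies a field $k$, use $k[[t]]$.) For $m=v(r)+1$, the map $P_0\to\cO/t^m$ kills $\fa_0$ but not $r$.
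\end{proof}
\end{lemma}

\begin{remark}\label{reduce}
A finite flat group scheme over $R$, together with any given $R$-point, descends to a finitely generated subring $R_0$. If $R_0\to\prod_iR_i$ is injective, then so is $A_0\to\prod_iA_0\ten R_i$, for any finite projective $R_0$-module $A_0$. Consequently, to prove for all valuative rings that $G$, or $G(R)$, is killed by a given integer, it suffices to treat the rings $\cO/t^m$. If $R$ is an $\Fp$-algebra, we need only those $\cO/t^m$ in which $p=0$. By Cohen's structure theorem, these are the rings $k[t]/t^m$.
\end{remark}

\section{Points over Valuative Rings}

Deligne's proof takes the norm of a function on $G$ which is multiplied by a constant under translation. He obtains this function from Cartier duality. For a non-commutative group, we construct one which is adapted to a single translation.

\begin{lemma}\label{hull}
Let $G$ be finite flat of order $N$ over a local ring $R$ with infinite residue field $k$, and let $g\in G(R)$. Suppose that $M=\rho(g)$ lies in a commutative subalgebra $\Lambda\subset\Mat_N(R)$ which is a direct summand as an $R$-module. Then $g^N=1$.
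\begin{proof}
We first choose an $R$-linear map $q:\Mat_N(R)\to\Lambda$ such that, for each of the finitely many points $s\in G(\bar k)$:
\begin{enumerate}
\item the endomorphism $\lambda\mapsto q(\lambda\rho(s))$ of $\Lambda\ten\bar k$ is bijective;
\item the solution $\lambda$ of $q(\lambda\rho(s))=1$ is a unit of $\Lambda\ten\bar k$.
\end{enumerate}
For fixed $s$, these conditions define a Zariski open subset of $\Hom_{\bar k}(\Mat_N(\bar k),\Lambda\ten\bar k)$. It is non-empty, since it contains $Y\mapsto\mathrm{pr}(Y\rho(s)^{-1})$ for any projection $\mathrm{pr}$ onto $\Lambda\ten\bar k$. As $k$ is infinite, the intersection of these open sets has a $k$-point, and we take $q$ to be any lift of it.

Extend $q$ to be $A$-linear. By the first condition, the endomorphism $\lambda\mapsto q(\lambda F)$ of the free $A$-module $\Lambda\ten A$ is bijective modulo every maximal ideal of $A$, and hence is bijective. There is therefore a unique $u\in\Lambda\ten A$ with
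$$
q(uF)=1,
$$
and $u$ is a unit by the second condition.

Let $\sigma$ be the $R$-algebra automorphism of $A$ given by $(\sigma a)(h)=a(gh)$. Then $\sigma(F)=MF$, and $\sigma$ commutes with $q$, so $q(\sigma(u)MF)=1$. Since $\sigma(u)M\in\Lambda\ten A$, uniqueness gives
$$
\sigma(u)M=u.
$$
Now $\Lambda\ten A$ is a commutative $\Lambda$-algebra, free of rank $N$, and $\sigma$ acts on it as a $\Lambda$-algebra automorphism. The norm $\Nm:\Lambda\ten A\to\Lambda$ thus satisfies $\Nm(\sigma u)=\Nm(u)$, which is a unit, and $\Nm(M)=M^N$. Hence $M^N=1$, so $g^N=1$.
\end{proof}
\end{lemma}

\begin{theorem}\label{points}
If $G$ is a finite flat group scheme of order $N$ over a valuative ring $R$, then $g^N=1$ for all $g\in G(R)$.
\begin{proof}
By Remark \ref{reduce}, we may take $R=\cO/t^m$. Replacing $\cO$ by $\cO[X]_{(t)}$, we may assume that the residue field is infinite. Let $K$ be the fraction field of $\cO$. Lift $\rho(g)$ to any matrix $\tilde M\in\Mat_N(\cO)$, and set
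$$
\tilde\Lambda=K[\tilde M]\cap\Mat_N(\cO).
$$
This is a commutative subalgebra containing $\tilde M$. The quotient $\Mat_N(\cO)/\tilde\Lambda$ is torsion-free, so $\tilde\Lambda$ is a direct summand. Lemma \ref{hull} now applies with $\Lambda=\tilde\Lambda\ten R$.
\end{proof}
\end{theorem}

Only the matrix was lifted in this proof; the group scheme need not lift.

\begin{example}\label{affine}
Points over valuative rings do not detect the exponent of a group scheme. Over a field of characteristic $p$, let $G$ be the group of matrices
$$
g=\begin{pmatrix}1+x&y\\0&1\end{pmatrix},\quad x^p=y^p=0,\qquad\text{so that}\qquad g^p=\begin{pmatrix}1&x^{p-1}y\\0&1\end{pmatrix}.
$$
Then $G$ is not killed by $p$. However, in $k[t]/t^m$ the equations $x^p=y^p=0$ force $x^{p-1}y=0$.
\end{example}

\section{The Layers of a Subgroup Scheme}

From now on, $k$ is an algebraically closed field of characteristic $p$, and $\cO=k[[t]]$, with valuation $v$. The valuation of a matrix is the least valuation of its entries. Let $R_m=\cO/t^m$, and fix a connected finite flat group scheme $G=\Spec A$ over $R_m$, of order $N=p^n$. For $l\le m$, write $G_l=G\ten R_l$.

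\subsection{Definitions}

\begin{definition}
Given a closed subgroup scheme $S=\Spec B$ of $G$, not necessarily flat, set
$$
\nu_s(S)=\dim_k t^sB/t^{s+1}B,\qquad 0\le s<m.
$$
\end{definition}

If $B\cong\bigoplus_j\cO/t^{\alpha_j}$ as a module, then $\nu_s(S)$ is the number of $j$ with $\alpha_j>s$. It is therefore a non-increasing function of $s$.

\begin{lemma}\label{layer}
Suppose that $\nu_s(S)=\nu$ for all $a\le s<a+c$, where $a\ge0$, $c\ge1$ and $a+c\le m$. Then there is a closed subgroup scheme $S^\flat\subset S\ten R_c$ such that:
\begin{enumerate}
\item $S^\flat$ is finite flat of order $\nu$ over $R_c$;
\item every point of $S(R_m)$ reduces modulo $t^c$ to a point of $S^\flat(R_c)$;
\item if $S$ is normal in $G$, then $S^\flat$ is normal in $G_c$.
\end{enumerate}
\begin{proof}
For a finite $R_m$-module $E$, define
$$
E^\flat=E/\{y\in E\colon t^ay\in t^{a+c}E\}.
$$
This is a functorial quotient of $E$, isomorphic to $t^aE/t^{a+c}E$, and it is a quotient algebra if $E$ is an algebra. Call $E$ \emph{adapted} if it is a sum of modules $\cO/t^\alpha$, each having $\alpha\le a$ or $\alpha\ge a+c$. The map $E\to E^\flat$ kills the summands of the first kind, and reduces those of the second kind modulo $t^c$. In particular, $E^\flat$ is then free over $R_c$. A free $R_m$-module $E$ is adapted, with $E^\flat=E\ten R_c$.

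We have $\cO/t^\alpha\ten\cO/t^\beta=\cO/t^{\min(\alpha,\beta)}$. It follows that if $E,E'$ are adapted, then so is $E\ten E'$, and
$$
(E\ten E')^\flat=E^\flat\ten E'^\flat
$$
as quotients of $E\ten E'$.

The hypothesis says that $B$ is adapted, with $B^\flat$ of rank $\nu$. The comultiplication, co-unit and antipode of $B$ therefore descend to $B^\flat$, making it a quotient Hopf algebra of $B\ten R_c$. Set $S^\flat=\Spec B^\flat$. A point $B\to R_m$ descends to $B^\flat\to R_c$, which gives the second statement. If $S$ is normal, then conjugation gives a map $B\to A\ten B$. This descends to $B^\flat\to(A\ten R_c)\ten B^\flat$, which gives the third.
\end{proof}
\end{lemma}

\begin{definition}
We call $S^\flat$ a \emph{layer} of $S$, of order $\nu$ and thickness $c$.
\end{definition}

Taking $c=1$ and applying Theorem \ref{basics}, we see that each $\nu_s(S)$ divides $p^n$.

\subsection{Two Estimates}\label{estimates}

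Fix a point $g\in G(R_m)$ and a matrix $\tilde M\in\Mat_N(\cO)$ lifting $\rho(g)$. Set
$$
\Phi=v(\tilde M^N-1),
$$
and assume throughout this subsection that $\Phi$ is finite. Theorem \ref{points} gives
\begin{equation}\label{atleast}
\Phi\ge m.
\end{equation}
As in \cite{Sch}, we exploit the fact that $p$th powers deepen congruences. Since $\cO$ has characteristic $p$, we have $\tilde M^N-1=(\tilde M^{N/p^i}-1)^{p^i}$, and so
\begin{equation}\label{deepen}
\Phi\ge p^i\,v(\tilde M^{N/p^i}-1),\qquad 0\le i\le n.
\end{equation}
A small value of $\Phi$ should be thought of as saying that $g$ comes close to generating $G$.

\subsubsection{Centralisers}

\begin{lemma}\label{generates}
Let $l\le m$, and let $S\subset G_l$ be a closed subgroup scheme containing the reduction of $g$. Then $S\ten R_{l'}=G_{l'}$ for some integer $l'$ with $0\le l'\le l$ and
$$
l'\ge l-\frac{\Phi}{p-1}.
$$
\begin{proof}
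For $0\le i\le n$, let $c_i$ be the number of $s$ in $[0,l)$ with $\nu_s(S)=N/p^i$. These values of $s$ are consecutive, and $\sum_ic_i=l$.

If $c_i>0$, then Lemma \ref{layer}, applied over $R_l$, gives a layer of order $N/p^i$ and thickness $c_i$ which contains $g$ modulo $t^{c_i}$. Applying Theorem \ref{points} to this layer, we find that $g^{N/p^i}=1$ in $G(R_{c_i})$. By (\ref{deepen}), $c_i\le\Phi/p^i$. Hence
$$
c_0\ge l-\sum_{i\ge1}\frac{\Phi}{p^i}=l-\frac{\Phi}{p-1}.
$$
Modulo $t^{c_0}$, the coordinate rings of $S$ and $G$ are both free of rank $N$, so the surjection between them is an isomorphism. Take $l'=c_0$.
\end{proof}
\end{lemma}

\begin{theorem}\label{comm}
$G_b$ is commutative for some integer $b$ with $0\le b\le m$ and
$$
b\ge m-\frac{2\Phi}{p-1}.
$$
\begin{proof}
The centraliser of $g$ is a closed subgroup scheme containing $g$. By Lemma \ref{generates}, $g$ is therefore central in $G_l$ for some $l\ge m-\Phi/(p-1)$. Since $G_l$ is finite and free, its centre is a closed subgroup scheme, whose formation commutes with base change. This subgroup contains $g$, so we may apply Lemma \ref{generates} a second time.
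\end{proof}
\end{theorem}

\subsubsection{The Frobenius kernel}

Let $\kappa$ be the length of the $\cO$-module $\omega=I/I^2$.

\begin{theorem}\label{length}
$$
\kappa\le m+\frac{p}{(p-1)^2}\,\Phi.
$$
\begin{proof}
Let $S=\Spec B$ be the kernel of the Frobenius homomorphism $G\to G^{(p)}$. It is a closed normal subgroup, and $B=A/(y^p\colon y\in I)$. Write $\nu_s(S)=p^{r(s)}$, and let $c_r$ be the number of $s$ in $[0,m)$ with $r(s)=r$. Thus $\sum_rc_r=m$.

Apply the functor $\flat$, with $a=s$ and $c=1$, to the surjection of algebras $B\to A/I^2=R_m\oplus\omega$. We obtain a surjection from the coordinate ring of a connected $k$-group scheme of order $p^{r(s)}$ onto the square-zero extension $k\oplus\omega^\flat$. By Theorem \ref{basics},
$$
\dim_kt^s\omega/t^{s+1}\omega=\dim_k\omega^\flat\le r(s).
$$
Summing over $s$ gives $\kappa\le\sum_rr\,c_r$.

Now suppose that $c=c_r>0$. Lemma \ref{layer} provides a finite flat normal subgroup $H\subset G_c$ of order $p^r$, contained in the Frobenius kernel. Applying Theorem \ref{points} to $G_c/H$, we see that $g^{N/p^r}$ lies in $H(R_c)$. Each entry of $\tilde M^{N/p^r}-1$ therefore has $p$th power divisible by $t^c$, so
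$$
v(\tilde M^{N/p^r}-1)\ge c/p.
$$
By (\ref{deepen}), $c_r\le\Phi/p^{r-1}$. Consequently
$$
\kappa\le\sum_{r\ge1}c_r+\sum_{r\ge2}(r-1)c_r\le m+\Phi\sum_{j\ge1}\frac{j}{p^j}=m+\frac{p}{(p-1)^2}\,\Phi.
$$
\end{proof}
\end{theorem}

Neither estimate involves the order of $G$ or the dimension of its tangent space.

\section{From Points to the Group Scheme}

We keep the notation of the previous section, and give two sufficient conditions for $G$ to be killed by $N$.

\subsection{Test Points}

Although $G$ need not lift to $\cO$ as a group, it does lift as a scheme. We choose a lift whose Jacobian is governed exactly by $\kappa$.

\begin{lemma}\label{lift}
There is an $\cO$-algebra $\tilde A=\cO[[x_1,\ldots,x_d]]/(f_1,\ldots,f_d)$, free of rank $N$, such that $\tilde A/t^m\cong A$ and
$$
\det(\partial f_i/\partial x_j)\in t^\kappa\tilde A^\times.
$$
\begin{proof}
By Theorem \ref{basics} and flatness, we may write
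$$
A=\cO[[x_1,\ldots,x_d]]/(t^m,h_1,\ldots,h_d),\qquad h_i\equiv x_i^{p^{e_i}}\pmod t,
$$
where $d=\dim_k\omega\ten k$. Write $\omega\cong\bigoplus_{i=1}^d\cO/t^{\alpha_i}$, so that $1\le\alpha_i\le m$ and $\sum\alpha_i=\kappa$. Let $D$ be the diagonal matrix with entries $t^{\alpha_i}$, and let $J=(\partial h_i/\partial x_j)$.

Over $A$, both $J$ and $D$ present the module $\Omega_{A/R_m}\cong A\ten\omega$. Over a Noetherian local ring, any presentation is the sum of a minimal presentation and a trivial one (\cite{Eis} Theorem 20.2), so two presentation matrices of the same size differ by invertible matrices on either side. Lifting these, we obtain an identity
$$
J=UDV+t^mE+\sum_lh_lE_l
$$
of matrices over $\cO[[x]]$, with $U$ and $V$ invertible.

Let $L=-E(0)\in\Mat_d(\cO)$, and set
$$
f_i=h_i+t^m\sum_jL_{ij}x_j,\qquad\tilde A=\cO[[x]]/(f_1,\ldots,f_d).
$$
The sequence $t,f_1,\ldots,f_d$ is regular, so $\tilde A$ is free of rank $N$ over $\cO$, and clearly $\tilde A/t^m=A$.

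Let $\tilde\m$ be the maximal ideal of $\tilde A$. In $\tilde A$ we have $h_l\in t^m\tilde\m$, and the entries of $E+L$ lie in $\tilde\m$. Over $\tilde A$, the new Jacobian matrix is therefore
$$
J+t^mL=U(D+t^mE')V=UD\,(1+t^mD^{-1}E')\,V,
$$
for some $E'$ with entries in $\tilde\m$. The matrix $t^mD^{-1}$ has entries in $\cO$, so the factor in brackets is invertible. Since $\det D=t^\kappa$, the result follows.
\end{proof}
\end{lemma}

In particular, $\tilde A[1/t]$ is \'etale over $k((t))$, so it splits over a finite extension. The ring of integers of that extension is again a power series ring over $k$. Passing to it is a faithfully flat base change which multiplies both $m$ and $\kappa$ by the ramification index, and which preserves the conclusion of Lemma \ref{lift}. We may therefore assume that there are $N$ distinct $\cO$-algebra maps
$$
Q:\tilde A\to\cO.
$$
We call these the \emph{test points}. Together they embed $\tilde A$ in $\cO^N$. The next lemma is the classical relation between Jacobian and conductor (compare Tate's appendix to \cite{MR}).

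\begin{lemma}\label{test}
If $y\in\tilde A$ satisfies $v(y(Q))\ge m+\kappa$ at every test point, then $y$ maps to zero in $A$.
\begin{proof}
Given $Q$, write $f_i=\sum_jb_{ij}\,(x_j-x_j(Q))$ in $\cO[[x]]$, and let $\Delta_Q\in\tilde A$ be the image of $\det(b_{ij})$. By Cramer's rule, $\Delta_Q$ annihilates each $x_j-x_j(Q)$, so it vanishes at the other test points. Its value at $Q$ is the Jacobian determinant there, which has valuation $\kappa$. Thus $t^\kappa\cO^N\subset\tilde A$, and so $y\in t^m\tilde A$.
\end{proof}
\end{lemma}

\subsection{Nearly Commutative Groups}

\begin{lemma}\label{nearly}
If $G_b$ is commutative for some $b\le m$ with $(p-1)b\ge m$, then $G$ is killed by $N$.
\begin{proof}
Let $\gamma:A\to A\ten A$ correspond to the commutator map $G\times G\to G$. A commutator is trivial when either argument is, so $\gamma(I)\subset I\ten I$. By hypothesis, $\gamma(I)\subset t^b(A\ten A)$. Since $I\ten I$ is a direct summand of $A\ten A$, we get
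$$
\gamma(I)\subset t^b(I\ten I).
$$
For an $R_m$-algebra $T$, let $\Gamma=G(T)$, and let $\Gamma(j)$ be the kernel of $G(T)\to G(T/t^jT)$. This consists of the maps $A\to T$ which send $I$ into $t^jT$. The inclusion above shows that $[\Gamma,\Gamma(j)]\subset\Gamma(j+b)$. As $\Gamma(0)=\Gamma$ and $\Gamma((p-1)b)=1$, the group $\Gamma$ is nilpotent of class at most $p-1$.

The ring $A$ is Artinian and local, so $I^{p^e}=0$ for some $e$. Then $F^{p^e}-1=(F-1)^{p^e}=0$, so $G$ is killed by $p^e$. The word $w$ of Theorem \ref{lazard} thus gives a commutative group law on each $G(T)$, functorially in $T$. This makes the scheme $G$ into a commutative finite flat group scheme of order $N$, with the same power maps as before. Theorem \ref{deligne} completes the proof.
\end{proof}
\end{lemma}

\section{Lagrange's Theorem in Characteristic $p$}

\begin{theorem}\label{main}
Let $R$ be a valuative $\Fp$-algebra, and $G$ a finite flat group scheme of order $N$ over $R$.
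\begin{enumerate}
\item If $p\ge7$, then $G$ is killed by $N$.
\item If $p=3$ or $5$, then $G$ is killed by $pN$. If $p=2$, then $G$ is killed by $4N$.
\end{enumerate}
\begin{proof}
By Remark \ref{reduce} and an extension of the residue field, we may take $R=R_m$, with $k$ algebraically closed. The quotient $G/G^0$ is then a constant group, so it is killed by its order. It therefore suffices to treat $G^0$, and we assume that $G$ is connected.

Choose $\tilde A$ as in Lemma \ref{lift}, and extend $\cO$ so that the $N$ test points exist. Lift $F$ to a matrix $\tilde F$ over $\tilde A$, and set
$$
\Phi=\min_Qv(\tilde F(Q)^N-1),
$$
the minimum being over the test points. For $c\ge0$ we have $\tilde F^{p^cN}-1=(\tilde F^N-1)^{p^c}$. Applying Lemma \ref{test} to the entries of this matrix, we find that
\begin{equation}\label{criterion}
p^c\,\Phi\ge m+\kappa\quad\Longrightarrow\quad G\text{ is killed by }p^cN.
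\end{equation}
In particular, we may assume that $\Phi$ is finite.

Let $Q$ be a test point attaining the minimum. It reduces to a point $g\in G(R_m)$, and $\tilde M=\tilde F(Q)$ lifts $\rho(g)$. The results of Section \ref{estimates} therefore hold for this value of $\Phi$. Theorem \ref{length} gives
\begin{equation}\label{key}
m+\kappa\le2m+\frac{p}{(p-1)^2}\,\Phi.
\end{equation}
By (\ref{atleast}), the right-hand side is at most $\bigl(2+p/(p-1)^2\bigr)\Phi$. The factor in brackets equals $4$ for $p=2$, and is less than $3$ for $p\ge3$. The second statement now follows from (\ref{criterion}).

Now take $p\ge7$. If $\Phi\ge m+\kappa$, then $G$ is killed by $N$, by (\ref{criterion}). If not, then (\ref{key}) gives
$$
\Phi<\frac{2(p-1)^2}{p^2-3p+1}\,m.
$$
By Theorem \ref{comm}, $G_b$ is commutative for some $b\le m$ with
$$
b\ge m-\frac{2\Phi}{p-1}>\frac{p^2-7p+5}{p^2-3p+1}\,m.
$$
Writing $p=7+z$, with $z\ge0$, we have
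$$
(p-1)(p^2-7p+5)-(p^2-3p+1)=z^3+12z^2+36z+1>0.
$$
Hence $(p-1)b>m$, and Lemma \ref{nearly} shows that $G$ is killed by $N$.
\end{proof}
\end{theorem}

For bases which are not valuative, the theorem has the following consequences.

\begin{corollary}\label{closure}
Let $p\ge7$, let $P$ be an $\Fp$-algebra, and let $G$ be a finite flat group scheme of order $N$ over $P/\fa$, for an arbitrary ideal $\fa$.
\begin{enumerate}
\item The restriction of $G$ to $P/\bar{\fa}$ is killed by $N$.
\item Suppose that $P$ is regular, that $\fa$ is generated by $l\ge1$ elements, and that $G$ lifts to a finite flat group scheme over $P/\fa^l$. Then $G$ is killed by $N$.
\end{enumerate}
\begin{proof}
The ideal $\bar{\fa}$ is integrally closed, so the first statement is a case of Theorem \ref{main}. Applied to the lift, it shows that the lift is killed by $N$ modulo $\overline{\fa^l}$. The Brian\c con--Skoda theorem for regular rings (\cite{LS}) states that $\overline{\fa^l}\subset\fa$, which gives the second statement.
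\end{proof}
\end{corollary}

\begin{remark}
For $p\ge7$, a counterexample to Grothendieck's question in characteristic $p$ would therefore have to become killed by its order on every truncated arc $\Spec k[t]/t^m$ in its base. The proof uses the bound $p\ge7$ only to ensure that the ranges covered by (\ref{criterion}) and by Lemma \ref{nearly} overlap.
\end{remark}

\end{document}
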